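\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Ex}[theorem]{Example}
\newtheorem*{question}{Question}
\newtheorem*{background}{Background and Summary of Results}
\newtheorem*{IG}{Intersection Graph}
\newtheorem*{organization}{Organization of the Paper}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}

\begin{document}
\title{Quasi-isometric rigidity of Artin groups of type $D_n$}
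\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an intersection graph to the central quotient of the Artin group of type $D_n$ and prove that quasi-isometries act on it. It follows that this quotient is quasi-isometrically rigid for $n\geq5$. As an application, we classify the irreducible Artin groups of spherical type up to quasi-isometry, apart from the single pair $(F_4,H_4)$. In particular, the groups of types $D_n$ and $E_n$ are neither quasi-isometric nor commensurable for $n=6,7,8$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{background}
An Artin group has \textit{spherical type} if its Coxeter group is finite. The irreducible ones are the groups $A(X)$, where $X$ is one of $A_n$, $B_n$, $D_n$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$, $H_4$ and $I_2(p)$. Paris classified them up to isomorphism \cite{Par}. Their classifications up to commensurability and up to quasi-isometry are harder. The cases understood so far are those which reduce to mapping class groups.

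\begin{remark}\label{Known}
\begin{enumerate}
\item The rank of $X$ is the cohomological dimension of $A(X)$, so it is a quasi-isometry invariant \cite{Ger}.
\item Modulo their centers, $A(A_n)$ and $A(B_n)$ are commensurable with $\Mod(S_{0,n+2})$, and $A(D_4)$ with $\Mod(S_{1,3})$; see \cite{CuP}, \cite{Sor}. For $n\geq3$, every self quasi-isometry of these mapping class groups is uniformly close to a left multiplication in the extended mapping class group \cite{BKMM}, \cite{Ham}.
\item Cumplido and Paris \cite{CuP} proved that an irreducible group of spherical type is commensurable with $A(A_n)$ exactly when it has type $A_n$ or $B_n$, or type $I_2(p)$ with $n=2$. They left six pairs undecided. Soroko \cite{Sor} proved that $A(D_4)$ is commensurable with neither $A(F_4)$ nor $A(H_4)$. This leaves $(D_6,E_6)$, $(D_7,E_7)$, $(D_8,E_8)$ and $(F_4,H_4)$.
\end{enumerate}
\end{remark}

We treat the remaining infinite family. Let $O_n$ be the disk with $n$ cone points of order $2$. Let $\widehat G_n$ be the group of automorphisms of $\pi_1(O_n)$ induced by homeomorphisms of this orbifold. Then $A(D_n)$ is commensurable with $\Z\times\widehat G_n$ (Lemma \ref{Model}).

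\begin{thmx}\label{Rigid}
Let $n\geq5$.
\begin{enumerate}
\item Every $(\lambda,\varepsilon)$-quasi-isometry of $\widehat G_n$ is within distance $C(n,\lambda,\varepsilon)$ of left multiplication by a unique element of $\widehat G_n$.
\item Every finitely generated group quasi-isometric to $A(D_n)$ has a homomorphism to $\widehat G_n$ with two-ended kernel and finite index image.
\end{enumerate}
\end{thmx}

\begin{thmx}\label{Classification}
Let $X\neq X'$ be irreducible spherical types with $\{X,X'\}\neq\{F_4,H_4\}$. Then $A(X)$ and $A(X')$ are quasi-isometric if and only if both types have rank $2$ or $\{X,X'\}=\{A_n,B_n\}$. In these cases the groups are commensurable.
\end{thmx}

Theorem \ref{Classification} settles three of the four pairs in Remark \ref{Known}(3), in the stronger quasi-isometric form. We do not settle the fourth.
\end{background}

\begin{IG}
Our plan is the one which Oh \cite{Oh} used for weakly special square complexes. One controls the images of top-dimensional flats, deduces that standard products and their intersections are preserved, and records the pattern in an intersection complex. In \cite{Oh} the first step is Huang's theorem on quasiflats in cube complexes \cite{Hua}. For mapping class groups it is available from \cite{BHS}. We know of no cubical or hierarchically hyperbolic structure on $\widehat G_n$ for $n\geq5$, so this step needs a new proof.

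We use instead that $\widehat G_n$ is virtually an iterated bundle of trees, of dimension $d=n-1$. A flat determines a locally finite $d$-cycle. The support of such a cycle is controlled under quasi-isometries, an idea used by Mosher and Whyte \cite{Mos} and by Bestvina, Kleiner and Sageev \cite{BKS}. We show that a cycle of Euclidean growth sees only finitely many ends of the fiber tree. Induction on the fibration then gives the following analogue of \cite{Hua} and \cite{BHS}. Sectors are defined in Section \ref{Products}.

\begin{thmx}\label{Quasiflats}
The image of a quasi-isometric embedding $\Z^{n-1}\to\widehat G_n$ is at finite Hausdorff distance from a finite union of sectors of standard products.
\end{thmx}

The \textit{intersection graph} has the analogues of Dehn twists as its vertices. Two of them are joined if they lie in a common standard flat.

\begin{thmx}\label{Invariance}
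For $n\geq5$, every quasi-isometry $f$ of $\widehat G_n$ induces an automorphism $\Phi$ of the intersection graph. It sends the standard flat generated by $\tau_1,\dots,\tau_d$ to within finite Hausdorff distance of the one generated by $\Phi(\tau_1),\dots,\Phi(\tau_d)$.
\end{thmx}

As for mapping class groups \cite{BKMM}, rigidity then becomes a combinatorial question. We answer it with Korkmaz's theorem on curve graphs of spheres \cite{Kor}.

\begin{question}
Are $A(F_4)$ and $A(H_4)$ quasi-isometric?
\end{question}
\end{IG}

\begin{organization}
Section \ref{Prelim} introduces the bundles, their cycles and their twists. Section \ref{Thin} describes the cycles of Euclidean growth and proves Theorem \ref{Quasiflats}. Section \ref{Graph} proves Theorem \ref{Invariance} and studies automorphisms of the intersection graph. Theorems \ref{Rigid} and \ref{Classification} are proved in Section \ref{Applications}.
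\end{organization}

\section{Preliminaries}\label{Prelim}

We write $Y\approx Y'$ if $Y$ and $Y'$ are at finite Hausdorff distance. The \textit{coarse intersection} of $Y$ and $Y'$ is $Z$ if $N_r(Y)\cap N_r(Y')\approx Z$ for all large $r$. The letters $c$ and $C$ denote positive constants which may change from line to line. \textbf{Chains and cohomology have coefficients in $\Z_2=\Z/2\Z$.}

\subsection{Tree Bundles}

Let $O$ be a compact hyperbolic orbifold with geodesic boundary, of one of two kinds: a sphere with $m\geq3$ holes, or $O_n$ with $n\geq4$, in which case we put $m=n+1$. The $m$ boundary components and cone points are the \textit{special points}. Let $\widetilde O\subset\mathbb H^2$ be the universal cover and let $\Delta=\pi_1(O)$.

The pure mapping class group $Q=Q_m$ of the sphere with $m$ punctures embeds in $\operatorname{Out}(\Delta)$ \cite{MH}. Let $G=G(O)$ be its preimage in $\operatorname{Aut}(\Delta)$. Its elements are represented by lifts of homeomorphisms to $\widetilde O$. The sequence
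$$1\longrightarrow\Delta\longrightarrow G\stackrel{p}{\longrightarrow}Q\longrightarrow1$$
splits, since the stabilizer of a boundary line of $\widetilde O$ is a pure braid group $\Z\times Q$. Put $d=m-2$.

The group $G(O_n)$ has finite index in $\widehat G_n$. If $O$ has no cone points, then $G=Q_{m+1}$ by the Birman exact sequence \cite{FM}. As $Q_3$ is trivial, we can argue by induction on $m$.

\begin{lemma}\label{Model}
$A(D_n)$ is commensurable with $\Z\times G(O_n)$.
\end{lemma}
\begin{proof}
By \cite{CrP} (see also \cite{All}), $A(D_n)=\Delta^+\rtimes\mathrm{Br}_n$. Here $\Delta^+$ is the subgroup of words of even length in $\Delta=\Z_2*\dots*\Z_2$, and the braid group $\mathrm{Br}_n$ has its usual action. This gives a map $A(D_n)\to\widehat G_n$ with finite index image. An element of the kernel is determined by its braid coordinate, which is a power of the full twist. So the kernel is infinite cyclic, and the exponent sum of the braid coordinate is injective on it. The two maps together embed $A(D_n)$ in $\Z\times\widehat G_n$ with finite index.
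\end{proof}

Generate $G$ by standard generators of $\Delta$ and generators of a section of $Q$. For $y\in Q$, the edges labelled by generators of $\Delta$ make $T_y=p^{-1}(y)$ a tree. Its space of ends is $G$-equivariantly identified with $\partial\Delta$. \textbf{Distances and balls refer to $G$, unless we speak of lengths in a tree.}

Let $V$ be the space of locally constant functions $\partial\Delta\to\Z_2$ modulo constants. For $g\in T_y$, let $V_g\subset V$ be spanned by the indicator functions of the branches of $T_y$ at $g$. Thus $V_g=gV_1$.

\begin{lemma}\label{Transport}
There is $C$ such that the following hold for all $y,y'\in Q$.
\begin{enumerate}
\item The medians in $T_y$ and $T_{y'}$ of three given ends are at distance at most $Cd(y,y')$.
\item The tree geodesic between $g,g'\in T_y$ lies in $B(g,Cd(g,g'))$.
\item If $g\in T_y$, then $V_g$ lies in the sum of the spaces $V_{g'}$ with $g'\in T_{y'}$ and $d(g,g')\leq Cd(y,y')$.
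\end{enumerate}
\end{lemma}
\begin{proof}
Right multiplication by a generator $u$ of $Q$ is a uniform quasi-isometry $T_y\to T_{yu}$. It moves points by $1$ and is the identity on ends. This gives (1) and (3) for adjacent $y,y'$, and hence in general.

For (2), let $L=d(g,g')$ and write $g^{-1}g'=\prod_ku_k\delta_ku_k^{-1}$, where $\delta_k$ is a generator of $\Delta$ or its inverse, and $u_k\in Q$ has length at most $L$. The partial products have length at most $2L$. Push the edge labelled $\delta_k$ back to $T_y$, one letter of $u_k$ at a time. Each step replaces a path by a path within bounded distance of it. We obtain a path in $T_y\cap B(g,CL)$ from $g$ to $g'$, and it contains the tree geodesic.
\end{proof}

\subsection{Top-dimensional Cycles}

A finite index subgroup of $G$ is an iterated extension of $d$ finitely generated free groups. It therefore acts freely and cocompactly on a contractible $d$-dimensional complex $\mathcal X$, which we identify coarsely with $G$. Put $D(G)=H^d(G;\Z_2G)=H^d_c(\mathcal X)$. A \textit{cycle} is a linear functional on $D(G)$, or equivalently a locally finite cellular $d$-cycle in $\mathcal X$.

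We have $V=H^1(\Delta;\Z_2\Delta)$, and $D(G)=V\otimes D(Q)$ with the diagonal action \cite[Theorem 3.5]{BE}. Define inductively $D_0(G)=V_1\otimes D_0(Q)$, starting from $\Z_2$ for the trivial group. This finite-dimensional subspace generates $D(G)$. The \textit{support} of a cycle $z$ is
$$\supp z=\{g\in G\mid z\text{ does not vanish on }gD_0(G)\}.$$
It is uniformly Hausdorff close to the cellular support.

For a clopen set $K\subset\partial\Delta$, the functional $z(K)=z(1_K\otimes\cdot)$ is a cycle of $Q$. For $w\in D(Q)$, the functional $z(\cdot\otimes w)$ is a locally finite $1$-cycle in each tree $T_y$.

The next two lemmas are standard; compare \cite{Ger}, \cite{Mos}, \cite{BKS}. Both rest on one observation. Suppose that a cellular map $h$ from a subcomplex of $\mathcal X$ to $\mathcal X$ moves points a bounded distance. By uniform contractibility, it is homotopic to the inclusion with bounded tracks. As there are no $(d+1)$-cells, $h_\#z=z$ near any point around which $z$ is carried by that subcomplex on a large enough ball.

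\begin{lemma}\label{QICycles}
A quasi-isometry $f$ of $G$ induces an automorphism $f_*$ of the space of cycles. The Hausdorff distance between $\supp f_*z$ and $f(\supp z)$ is bounded in terms of the quasi-isometry constants. The same holds for $\Z\times G$, with the complex $\R\times\mathcal X$.
\end{lemma}
\begin{proof}
Approximate $f$ and a quasi-inverse by cellular maps, and apply the observation to their two compositions.
\end{proof}

\begin{lemma}\label{Local}
Let $R>0$.
\begin{enumerate}
\item Let $Y\subset G$ have asymptotic dimension less than $d$. There is $R'$ such that no cycle $z$ has a point $x\in\supp z$ with $\supp z\cap B(x,R')\subset N_R(Y)$.
\item Let $\Omega\subset\R^d$ be a product of lines and half-lines, and let $\varphi:\Omega\to G$ be a coarse embedding. The support of the chain $\varphi_\#[\Omega]$ is $\approx\varphi(\Omega)$. Moreover, there is $R'$ with the following property. If $d(x,\partial\Omega)>R'$ and $\supp z\cap B(\varphi(x),R')\subset N_R(\varphi(\Omega))$, then $z$ agrees on $B(\varphi(x),R)$ with $0$ or with $\varphi_\#[\Omega]$.
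\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the inclusion of $N_R(Y)$ factors, up to bounded distance, through the nerve of a cover of multiplicity at most $d$. This nerve has no $d$-cells, so the observation gives $z=0$ near $x$.

In (2), choose a cellular coarse inverse $\psi:N_R(\varphi(\Omega))\to\Omega$. Away from $\partial\Omega$ we have $\psi_\#\varphi_\#[\Omega]=[\Omega]$, which gives the first assertion. Near $x$, the chain $\psi_\#z$ is a cycle and hence a multiple of $[\Omega]$. Finally, $z=\varphi_\#\psi_\#z$ near $\varphi(x)$.
\end{proof}

\begin{lemma}\label{Growth}
There is $c$ such that $|\supp z\cap B(g,r)|\geq cr^d$ for every cycle $z$, every $g\in\supp z$ and every $r\geq1$.
\end{lemma}
\begin{proof}
Choose a branch $K$ at $g$ with $p(g)\in\supp z(K)$. By induction, $\supp z(K)$ has at least $cr^{d-1}$ points $y$ within distance $r$ of $p(g)$. For each of them choose $w\in yD_0(Q)$ with $z(1_K\otimes w)\neq0$. By Lemma \ref{Transport}(3), the $1$-cycle $z(\cdot\otimes w)$ in $T_y$ passes through $B(g,Cr)$. It contains a ray starting there, which gives $r$ points of $\supp z\cap T_y$ in $B(g,(C+1)r)$. Now rescale $r$.
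\end{proof}

\subsection{Walls, Regions and Twists}

A \textit{curve} in $O$ is a curve in the sphere with $m$ punctures, and we represent it by a geodesic in $O$. A curve surrounding exactly two cone points is \textit{degenerate}: its geodesic is an arc between them.

The \textit{walls} of a multicurve $\mu$ are the lines in $\widetilde O$ covering its geodesics, together with the boundary lines of $\widetilde O$. The \textit{regions} of $\mu$ are the closures of the components of the complement of the walls. Walls and regions form a bipartite tree $\mathcal T_\mu$ under inclusion; compare \cite{KLS}. Each region $U$ covers a piece of $O$ cut along $\mu$, and its stabilizer $\Delta_U$ is not virtually cyclic. No region covers the disk bounded by a degenerate curve. For a wall $\ell$, let $\ell_y$ be the line in $T_y$ with the same ends.

\begin{definition}[Twists and Intersection Graph]
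A \textit{twist} is a boundary line, or a region $v$ of a single curve $\gamma$. In the first case we identify it with a generator of its stabilizer in $\Delta$. In the second case we say that it lies \textit{over} $\gamma$, and we identify it with the lift of the Dehn twist $T_\gamma$ which fixes $\Delta_v$ pointwise.

Two distinct twists are \textit{adjacent} if they are intersecting regions over equal or disjoint curves, or if one is a boundary line contained in the other. This defines the \textit{intersection graph} $I(G)$.
\end{definition}

Let $\mu$ be a pants decomposition and $\ell$ a wall of $\mu$. Consider the regions over curves of $\mu$ which contain $\ell$, together with $\ell$ itself if it is a boundary line. These are $d$ pairwise adjacent twists. They generate a group $\Pi(\mu,\ell)\cong\Z^d$, which we call a \textit{standard flat}. Any two adjacent twists belong to a standard flat. Standard flats are undistorted, because $G$ virtually embeds in the mapping class group of a surface cover of $O$ with a marked point, where abelian subgroups are undistorted \cite{FLM}.

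A \textit{flip} of a twist $\tau$ of $\Pi(\mu,\ell)$ is another twist adjacent to all the remaining ones. Every $\tau$ has a flip which completes the remaining twists to a standard flat:
\begin{itemize}
\item If $\tau$ lies over $\gamma$ and $\ell$ does not, replace $\gamma$ by another curve disjoint from $\mu-\gamma$.
\item Otherwise, the remaining twists all contain one region $U$ of $\mu$ next to $\ell$. Replace $\ell$ by another wall of $U$. The new twist is that wall if it is a boundary line, and otherwise the region on its far side.
\end{itemize}

\begin{Ex}\label{Four}
Let $O=O_n$ with $n\geq5$. Let $\mu$ contain disjoint degenerate curves $\gamma_0,\gamma_1$ and a curve $\gamma_2$ surrounding exactly their four cone points. Let $\ell$ lie over $\gamma_0$. Then $\Pi(\mu,\ell)$ has two twists $\tau_0,\tau_0'$ over $\gamma_0$, and twists $\tau_1,\tau_2$ over $\gamma_1,\gamma_2$. Any two of these four twists have flips which are distinct and not adjacent.

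Indeed, both regions of $\mu$ next to $\ell$ cover the pair of pants bounded by $\gamma_0,\gamma_1,\gamma_2$. So $\tau_0$ and $\tau_0'$ have flips over $\gamma_1$ and over $\gamma_2$. Their flips over $\gamma_1$ are at distance two in the tree of regions of $\gamma_1$, and so are disjoint. For $j=1,2$, the twist $\tau_j$ has a flip over a curve crossing $\gamma_j$, and these two curves cross each other.
\end{Ex}

\section{Thin Cycles}\label{Thin}

A cycle $z$ is \textit{thin} if $|\supp z\cap B(x,r)|\leq Cr^d$ for some $C$, all $x\in G$ and all $r\geq1$. Sums of thin cycles are thin, and so are their images under quasi-isometries. By Lemma \ref{Local}(2), a quasi-isometrically embedded $\Z^d$ is $\approx$ the support of a thin cycle. A standard flat $\Pi$ carries exactly one non-zero cycle in its neighborhoods, denoted by $z_\Pi$.

\subsection{Standard Products}\label{Products}

Let $\mu$ be a multicurve whose pieces are pairs of pants and four-holed spheres $W_1,\dots,W_l$, where special points count as holes. The group $\PMod(W_j)$ is free. Realize it, through a homomorphic section, by mapping classes supported in the interior of $W_j$. Choose in it a geodesic ray $w_j(s)$ which is \textit{irrational}, meaning that it does not converge to an end of a Dehn twist subgroup. The set
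$$\cB=\Big\{\prod_{\gamma\in\mu}T_\gamma^{t_\gamma}\prod_jw_j(s_j)\ \Big|\ t_\gamma\in\Z,\ s_j\geq0\Big\}$$
is a \textit{standard product} of $Q$.

\begin{definition}[Standard Product]
A \textit{standard product} $\cP\subset G$ over $\cB$ is a set of one of two kinds.
\begin{enumerate}
\item Choose a wall $\ell$ of $\mu$. Take the product of the regions over $\mu$ which contain $\ell$, of $\ell$ if it is a boundary line, and of the lifts of the rays $w_j$ which fix $\ell$.
\item Choose a region $U$ of $\mu$ covering a pair of pants, and a geodesic ray in $\Delta_U$ which does not converge to an end of a wall. Take the product of this ray, of the regions over $\mu$ which contain $U$, and of the lifts of the rays $w_j$ which fix $\Delta_U$.
\end{enumerate}
Here each twist may be raised to any integer power. A twist of $\cP$ \textit{borders} the lift of $w_j$ if it occurs in a power of the corresponding lift of a boundary twist of $W_j$. The twists which border the ray in $\Delta_U$ are those over the boundary curves of the pair of pants.
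\end{definition}

Thus $\cP$ is a coarsely embedded product of lines and half-lines, with $d$ \textit{coordinates}, each a twist or a ray. Changing the sections changes a ray only by twists which border it. Up to uniformly bounded distance, the fiber $\cP_y$ over $y\in\cB$ is the line $\ell_y$ in case (1) and a ray in case (2).

If $O$ has no cone points, the twists of $G=Q_{m+1}$ are its Dehn twists, and the two definitions of standard product agree. The twists bordering a ray are then the boundary curves of its four-holed sphere. If $O=O_n$, every ray is bordered by at least one twist.

A \textit{subproduct} is obtained by setting some coordinates to zero, while keeping every twist which borders a kept ray. A \textit{face} is obtained from a subproduct by choosing a sign for each kept twist which borders no kept ray. Its \textit{boundary} is the set where a ray coordinate or a signed coordinate vanishes. A \textit{sector} is a face of dimension $d$. We identify faces which are at finite Hausdorff distance.

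Now fix a subproduct of $\cB$, and let $\nu$ be the multicurve of its twists. A region of $\nu$ is \textit{active} if it covers some $W_j$ whose ray is kept. If $U$ is inactive, every $y$ in the subproduct has a lift $y^U$ fixing $\Delta_U$ pointwise. Left multiplication by $y^U$ is an isometry $T_1\to T_y$. We need two estimates, in which \textbf{the constants do not depend on $y$.}

\begin{lemma}\label{Twisting}
Let $\ell$ be a wall over $\gamma\in\nu$ between inactive regions $U$ and $U'$. Let $Z$ and $Z'$ be finite sets of ends lying strictly on opposite sides of $\ell$. Then their projections to $\ell_y$ have bounded diameter and are at least $c|t_\gamma|-C$ apart in $T_y$.
\end{lemma}
\begin{proof}
Let $Z$ lie on the side of $U$. The map $y^U$ fixes the limit set of $U$ and preserves the set of ends beyond each wall of $U$. So $Z$ projects near $y^Ux$, for a fixed point $x\in\ell_1$. Likewise $Z'$ projects near $y^{U'}x$. The two lifts differ by the $t_\gamma$-th power of a fixed translation along $\ell$.
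\end{proof}

For the second estimate, let $U$ be an active region, covering $W$ with ray $w(s)$. Collapse each boundary curve and boundary component of $W$ to a point, and give the result the flat metric of a square pillowcase. Pull this metric back to $U$ with each wall collapsed to a point. We obtain a CAT(0) space $\widehat U$ which is Euclidean away from its \textit{singular points}, one for each wall of $U$. Its geodesics are concatenations of saddle connections and straight rays or lines.

The space $\widehat U$ is quasi-isometric to a Cayley graph of $\Delta_U$ with the cosets of the wall stabilizers coned off. Hence it is hyperbolic, and there is a coarsely Lipschitz map $T_1\to\widehat U$ which sends geodesics to unparametrized quasi-geodesics \cite{KR}. This map sends each wall, and everything beyond it, near the corresponding singular point. On ends it gives a map
$$a:\partial\Delta\to\widehat U\cup\partial\widehat U,$$
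which is injective over $\partial\widehat U$.

The element $w(s)$ acts affinely, with derivative $M_s\in\mathrm{PSL}_2(\Z)$. Define the \textit{$s$-metric} on $\widehat U$ by giving a vector $u$ the length $\|M_s^{-1}u\|$. All these metrics are isometric and have the same geodesics. By equivariance, if $y$ has $W$-coordinate $s$, the description above holds for $T_y$ and the $s$-metric, with the same constants. In particular:
\begin{itemize}
\item[$(\star)$] if the images of two geodesics of $T_y$ fellow travel for $s$-length $L$, then the geodesics share at least $cL-C$ edges.
\end{itemize}

The ray $w(s)$ converges to an irrational direction $\theta$. The following facts come from its continued fraction expansion.
\begin{itemize}
\item[(M1)] $\|M_s\|/s\to\infty$.
\item[(M2)] If $u$ is not parallel to $\theta$, then $\|M_s^{-1}u\|\geq c_u\|M_s\|$ for large $s$.
\item[(M3)] If $u$ is a unit vector parallel to $\theta$, then $\|M_s^{-1}u\|\leq C/\|M_s\|$ for infinitely many $s$.
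\end{itemize}
Indeed, $s$ is comparable to the sum of the $k$ partial quotients used so far, while $\|M_s\|$ is at least $c\,2^{k/2}$ times the largest one. This gives (M1). The directions of the columns of $M_s$ tend to $\theta$, which gives (M2). Finally, (M3) holds where the ray passes a pair of consecutive convergents.

\begin{lemma}\label{Intersection}
The coarse intersection of two standard products $\cP$ and $\cP'$ is a subproduct of each of them. The twists kept in it are twists of both. The rays kept in it are bordered by the same twists in $\cP$ and $\cP'$, and they agree modulo those twists.
\end{lemma}
\begin{proof}
For $m=3$ this is clear, since $G=\Delta$. In general, by induction, the bases intersect coarsely in a common subproduct $\cB''$, with multicurve $\nu$. We must find the points close to both $\cP_y$ and $\cP'_y$, for $y\in\cB''$. Since the fibers are uniformly properly embedded, closeness may be measured in $T_y$.

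Each of $\cP,\cP'$ determines a vertex of $\mathcal T_\nu$. This vertex is its wall, if that is a wall of $\nu$. Otherwise it is the inactive region which contains its wall or its pants region.

\textbf{Case 1.} The two vertices are the same wall $\ell$. The coarse intersection is then the union of the lines $\ell_y$ for $y\in\cB''$. This is a subproduct as in the statement.

\textbf{Case 2.} The vertices are not the same wall, and there is an inactive region $U$ such that each is $U$ or a wall of $U$. Then $\cP_y$ and $\cP'_y$ are the translates by $y^U$ of $\cP_1$ and $\cP'_1$. The lifts $y^U$ are products of the twists over $\nu$ which contain $U$ and of lifts of the kept rays. So they form a subproduct of both $\cP$ and $\cP'$.

If $\cP_1$ and $\cP_1'$ have no common end, this subproduct is the coarse intersection. If they have a common end, then the stabilizers of the defining walls or regions have infinite intersection, because they are quasiconvex. A pair of pants has no essential subsurface except itself and its boundary annuli. Equal walls were treated in Case 1, so both products must be given by the same pants region and the same ray. That ray is then kept as well, and so are the twists which border it.

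\textbf{Case 3.} Otherwise, the interior of the path between the two vertices contains an active region, or a wall between two inactive regions. In the first situation, $\cP_y$ and $\cP'_y$ map near distinct singular points of that region. Their distance in $T_y$ is at least $c\|M_s\|-C$ by (M2). In the second situation, their distance is at least $c|t_\gamma|-C$ by Lemma \ref{Twisting}, and $\gamma$ borders no kept ray.

In both situations one coordinate of $\cB''$ is bounded on the coarse intersection. We set it to zero, which gives a smaller subproduct, and repeat. This process ends in Case 2.
\end{proof}

We record two consequences. First, the coarse intersection of two faces $F,F'$ is a finite union of faces, and it lies near the boundary of $F$ unless $F$ lies in a neighborhood of $F'$. Second, a sector of $\cP$ comes close to a different standard product only near its boundary.

\subsection{The Structure of Thin Cycles}

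\begin{proposition}\label{Atoms}
Let $z$ be a thin cycle of $G$. There are a finite set $\Xi\subset\partial\Delta$ and thin cycles $z_\xi$ of $Q$, for $\xi\in\Xi$, such that $z(K)=\sum_{\xi\in K\cap\Xi}z_\xi$ for every clopen set $K$.
\end{proposition}
\begin{proof}
Let $K_1,\dots,K_N$ be disjoint clopen sets with $z(K_i)\neq0$. We first bound $N$.

Choose $y_i\in Q$ and $w_i\in y_iD_0(Q)$ with $z(1_{K_i}\otimes w_i)\neq0$. The $1$-cycle $z(\cdot\otimes w_i)$ in $T_{y_i}$ contains a ray converging to a point $\eta_i\in K_i$. For a large integer $r$, choose a point $g_i$ on this ray with $d(1,g_i)=r$. Then $g_i\in\supp z$, and $g_i$ is within a distance independent of $r$ from the ray of $T_1$ towards $\eta_i$.

The ends $\eta_i$ are distinct, so the tree geodesic between far points of two such rays passes through a fixed bounded set. By Lemma \ref{Transport}(2), $d(g_i,g_j)\geq3\delta r$ for $i\neq j$ and large $r$, where $\delta\in(0,1)$ depends only on $G$. The balls $B(g_i,\delta r)$ are thus disjoint subsets of $B(1,2r)$. Lemma \ref{Growth} and thinness give $Nc(\delta r)^d\leq C(2r)^d$, which bounds $N$.

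Let $\Xi$ be the set of points all of whose neighborhoods contain a clopen set $K$ with $z(K)\neq0$. By the bound on $N$, it is finite. By compactness, $z(K)=0$ whenever $K\cap\Xi=\emptyset$. So $z(K)$ takes a constant value $z_\xi$ on the clopen sets with $K\cap\Xi=\{\xi\}$, and the formula follows.

Finally, fix $y\in Q$, and choose $g\in T_y$ with a branch $K$ such that $K\cap\Xi=\{\xi\}$. As in the proof of Lemma \ref{Growth}, each point of $\supp z_\xi\cap B(y,r)$ has $r$ points of $\supp z\cap B(g,Cr)$ above it. Hence $z_\xi$ is thin.
\end{proof}

The next theorem contains Theorem \ref{Quasiflats}.

\begin{theorem}\label{Sectors}
For every thin cycle $z$ of $G$ there is a finite set $S(z)$ of sectors such that $\supp z\approx\bigcup_{\sigma\in S(z)}\sigma$. Moreover, $S(z+z')$ is the symmetric difference of $S(z)$ and $S(z')$.
\end{theorem}
\begin{proof}
We use induction on $m$. The trivial group has its one point as its only sector. Let $\Xi$ and $z_\xi$ be given by Proposition \ref{Atoms}.

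\textbf{Step 1. Reduction to one sector of $Q$.}
For a sector $\sigma$ of $Q$, put $E=E_\sigma=\{\xi\in\Xi\mid\sigma\in S(z_\xi)\}$. Then $\sigma\in S(z(K))$ if and only if $|K\cap E|$ is odd. In particular $|E|$ is even, and $E$ is empty for all but finitely many $\sigma$.

Let $[E]_y$ be the union of the edges of $T_y$ which divide $E$ into two odd parts. It is an edge-disjoint union of lines which pair off the points of $E$. Put $Y_\sigma=\bigcup_{y\in\sigma}[E]_y$. We claim that
$$\supp z\approx\bigcup_\sigma Y_\sigma.$$

There are only finitely many different cycles $z(K)$, so the inductive Hausdorff bounds hold for all of them at once. Let $g\in\supp z$. Then $p(g)\in\supp z(K)$ for some branch $K$ at $g$, so $p(g)$ is near a point $y$ of some $\sigma\in S(z(K))$. By Lemma \ref{Transport}(3), $1_K$ is a sum of branches of $T_y$ near $g$. One of them contains an odd number of points of $E_\sigma$, so $g$ is near $Y_\sigma$. Conversely, an edge of $[E]_y$ with $y\in\sigma$ cuts off a branch $K$ such that $y$ is near $\supp z(K)$. By Lemma \ref{Transport}(3) again, this edge is near $\supp z$. The claim follows.

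Fix $\sigma$, and let $\cB$ be its standard product, with multicurve $\mu$. By the claim,
\begin{equation}\label{Count}
|Y_\sigma\cap B(x,r)|\leq Cr^d\qquad\text{for all }x\in G\text{ and }r\geq1.
\end{equation}

\textbf{Step 2. For every active region $U$, all fibers of $a:E\to\widehat U\cup\partial\widehat U$ have even cardinality.}
Suppose not. For two walls $b,b'$ of $U$, call the shortest segment from $b_y$ to $b'_y$ their \textit{bridge} over $y$. Its image in $\widehat U$ follows the geodesic $[b,b']$, and its endpoints are medians of ends of the two walls. So Lemma \ref{Transport} gives the following: if the bridge over $y_0$ has length at most $r$, then the bridge over $y$ lies within distance $C(r+d(y,y_0))$ of it. Here $C$ does not depend on the walls.

\textbf{Case 1.} No point of $a(E)$ is the end of a straight ray parallel to $\theta$.

Let $\xi,\xi'\in E$ have distinct images. The geodesic from $a(\xi)$ to $a(\xi')$ contains a saddle connection or a straight ray, and its direction is not $\theta$. Let $b,b'$ be the endpoints of the saddle connection, or singular points near the endpoints of a long fixed piece of the ray. By (M2), for large $s$ the segment $[b,b']$ fellow travels this geodesic for $s$-length at least $c\|M_s\|$. Indeed, in the second situation the errors at the endpoints are at most $C\|M_s\|$, and we take the piece long enough to exceed them. By $(\star)$, the line from $\xi$ to $\xi'$ in $T_y$ shares at least $c\|M_s\|$ edges with the bridge.

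There are finitely many such pairs $\xi,\xi'$. Since some fiber of $a$ is odd, $[E]_y$ contains the line of one of them for every $y$. Now let $y$ range over the at least $cr^{d-1}$ points of $\sigma$ which have $s\geq r$ and all coordinates at most $2r$ in absolute value. We obtain
$$|Y_\sigma\cap B(1,Cr)|\geq cr^{d-1}\min_{s\geq r}\|M_s\|.$$
By (M1), this contradicts \eqref{Count}.

\textbf{Case 2.} For some $\xi\in E$, the point $a(\xi)$ is the end of a straight ray parallel to $\theta$.

Take a large $s$ as in (M3), and take a segment of this ray of $s$-length $s$. Choose it so far out that, in the $0$-metric, it is followed by the geodesics to $a(\xi)$ from all the other points of $a(E)$. Let $b,b'$ be singular points at bounded $s$-distance from its endpoints.

A straight segment of $s$-length $s$ meets at most $Cs$ squares of the square tiling for the $s$-metric. So the bridge of $b$ and $b'$ over $w(s)$ has length at most $Cs$. In the $0$-metric, the segment has length at least $cs\|M_s\|$ by (M3), while $b$ and $b'$ are within $C\|M_s\|$ of its endpoints.

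Let $y\in\sigma$ have $W$-coordinate $0$ and all other coordinates at most $s$ in absolute value. There are at least $cs^{d-2}$ such points. The set $[E]_y$ contains a line ending at $\xi$. By $(\star)$, this line shares at least $cs\|M_s\|$ edges with the bridge over $y$. All these bridges lie in one ball of radius $Cs$. That ball therefore contains at least $cs^{d-1}\|M_s\|$ points of $Y_\sigma$. By (M1), this again contradicts \eqref{Count}.

\textbf{Step 3. Every point of $E$ lies in the limit set of a region of $\mu$.}
Otherwise, a ray towards some $\xi\in E$ crosses infinitely many walls. All but finitely many of them separate $\xi$ from the rest of $E$. By Step 2, the ray eventually crosses only inactive regions. Choose $N$ of these later walls which lie over the same curve $\gamma$.

For $y\in\sigma$, the set $[E]_y$ contains a line ending at $\xi$. By Lemma \ref{Twisting}, this line runs along each of the $N$ walls for length at least $c|t_\gamma|-C_N$. Two of these walls overlap in $T_y$ by at most $C_N$. The $N$ segments lie between two medians of fixed ends. By Lemma \ref{Transport}, they lie in $B(1,Cd(1,y)+C_N)$. Here $c$ and $C$ do not depend on $N$.

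Let $y$ range over the points of $\sigma$ which have $|t_\gamma|\geq r$ and all coordinates at most $2r$ in absolute value. For large $r$ we obtain $|Y_\sigma\cap B(1,Cr)|\geq cNr^d$. This contradicts \eqref{Count} once $N$ is large.

\textbf{Step 4. The support lies near finitely many standard products.}
By Steps 2 and 3, each point of $E$ is an end of a wall or a limit point of a pants region. So it belongs to a component of the forest obtained from $\mathcal T_\mu$ by deleting the active regions. By Step 2, the number of points of $E$ beyond each active region next to such a component is even. As $|E|$ is even, the component itself contains an even number of points of $E$.

Pair off $E$ within these components. Then $[E]_y$ is the sum of the lines of these pairs, so it lies in their union. The two ends of a pair are joined by a finite chain of walls and pants regions, which does not depend on $y$. For a pants region $U$, the element $y^U$ carries the picture in $T_1$ to the picture in $T_y$. Hence consecutive walls $\ell_y$ of the chain are at bounded distance. So the line of the pair lies in a bounded neighborhood of these walls and of at most two rays $y^U\rho$, where $\rho\subset\Delta_U$ is fixed. These are fibers of standard products over $\cB$.

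By Step 1, it follows that $\supp z\subset N_R(\cP_1\cup\dots\cup\cP_k)$ for some $R$ and some distinct standard products $\cP_i$.

\textbf{Step 5. Conclusion.}
Let $F$ be a sector of $\cP_i$. By Lemma \ref{Intersection}, points of $F$ far from its boundary are far from the other $\cP_j$. By Lemma \ref{Local}(2), near each such point $z$ is either zero or the fundamental chain of $F$. These points form a coarsely connected set, so the same alternative holds at all of them. Let $S(z)$ consist of the sectors for which the second alternative holds. The formula for $S(z+z')$ is then clear.

Every sector in $S(z)$ lies in a neighborhood of $\supp z$. Away from these sectors, $\supp z$ lies in a fixed neighborhood of the boundaries of the sectors of the $\cP_i$. The union of these boundaries has asymptotic dimension less than $d$, by the finite union theorem \cite{BD}. So Lemma \ref{Local}(1) bounds the distance from any point of $\supp z$ to the sectors in $S(z)$.
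\end{proof}

\section{The Intersection Graph}\label{Graph}

\textbf{In this section, $G=G(O_n)$ with $n\geq5$.} We denote the boundary component of $O_n$, and the corresponding puncture, by $\infty$. We shall use one observation twice. If a family of curves fills a subsurface containing $\infty$, then any two boundary lines are separated by a wall of one of these curves. Indeed, an arc from $\infty$ to itself which misses the family lies in a collar of $\infty$.

\subsection{Quasi-isometry Invariance}

\begin{lemma}\label{Stars}
The stars of two distinct vertices of $I(G)$ have infinite symmetric difference.
\end{lemma}
\begin{proof}
If the vertices lie over distinct curves, there are infinitely many curves which miss the first and cross the second. Each has a region adjacent to the first vertex and not to the second. The same argument applies if the first vertex is a boundary line and the second is a region.

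If the vertices are regions over one curve, then infinitely many regions over that curve are adjacent to the first and not to the second.

If both are boundary lines, then infinitely many curves have a wall separating them, since the complement of any finite set of curves still fills. For each such curve, take the region containing the first line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Invariance}]
A face of dimension one is a \textit{twist ray} $\{\tau^t\mid\pm t\geq0\}$. A face of dimension two is either a quadrant spanned by two adjacent twists, or the product of an irrational ray and the whole line of a bordering twist. So it contains exactly two twist rays, which belong to adjacent twists or to the same twist.

Let $\Lambda$ be the group generated by $k$ twists of a standard flat. By flipping the other twists and applying Lemma \ref{Intersection}, we see that $\Lambda$ is the coarse intersection of finitely many standard flats. By Lemma \ref{QICycles}, Theorem \ref{Sectors} and Lemma \ref{Intersection}, $f(\Lambda)$ is $\approx$ a finite union of faces. Their dimensions are at most $k$, by asymptotic dimension. In the same way, the images of the coordinate hyperplanes of $\Lambda$ are $\approx$ finite unions of faces of dimension less than $k$.

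We claim that a neighborhood of the image of each orthant of $\Lambda$ contains a face of dimension $k$. Let $F$ be a $k$-dimensional face of $f(\Lambda)$. The points of $F$ far from its boundary form a coarsely connected set which is far from the images of the hyperplanes. So $F$ lies near the image of a single orthant. If some orthant received no such face, its image would lie near a finite union of sets of asymptotic dimension less than $k$. This is impossible, and the claim follows.

For $k=1$, the claim says that $f$ sends twist rays to twist rays, up to finite Hausdorff distance. This map is a bijection, as the same applies to a quasi-inverse.

For $k=2$, note that a quadrant contains only two twist rays. So rays of adjacent twists are sent to the two twist rays of a face of dimension two. These belong to adjacent or equal twists.

For a twist ray $\rho$, let $\mathcal N(\rho)$ be the set of rays of the twists in the star of its twist. The previous paragraph, applied to $f$ and to a quasi-inverse, shows that $f(\mathcal N(\rho))$ and $\mathcal N(f(\rho))$ have finite symmetric difference. The two rays of one twist have the same set $\mathcal N$. By Lemma \ref{Stars}, their images again belong to one twist. Thus $f$ induces a bijection $\Phi$ of twists, and $\Phi$ and its inverse preserve adjacency.

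Finally, let $k=d$ and $\Lambda=\Pi$. The image of an orthant contains a sector, and it does not contain both rays of any twist. So this sector has no ray coordinate, and it is the orthant spanned by the images of the $d$ twist rays. Hence the $\Phi$-images of the twists of $\Pi$ generate a standard flat $\Pi'$, which lies in a neighborhood of $f(\Pi)$. The cycle $f_*^{-1}z_{\Pi'}$ is non-zero and is supported near $\Pi$, so it equals $z_\Pi$. Therefore $f(\Pi)\approx\Pi'$.
\end{proof}

\subsection{Automorphisms}

Let $\mathcal C$ be the curve graph of $S_{0,n+1}$. For a boundary line $\ell$, send each curve to its region containing $\ell$. This identifies $\mathcal C$ with the link of $\ell$ in $I(G)$.

\begin{lemma}\label{Boundary}
Every automorphism of $I(G)$ permutes the boundary lines.
\end{lemma}
\begin{proof}
We show that no automorphism sends a region $v$, over a curve $\gamma$, to a boundary line. Let $Y$ be the side of $\gamma$ which is not covered by $v$.

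\textbf{Case 1.} Suppose that $Y$ is not a pair of pants. Each curve in $Y$ has exactly one region which meets $v$, and that region contains $v$. These regions are adjacent to all the other vertices of the link of $v$. So this link is a non-trivial join. The graph $\mathcal C$ is not a join, because it has infinite diameter.

\textbf{Case 2.} Suppose that $Y$ is a pair of pants. Then either $\gamma$ is degenerate, or $v$ covers the side of $\gamma$ containing $n-1\geq4$ cone points. In both situations, $v$ belongs to a standard flat as in Example \ref{Four}.

Call two vertices of a $d$-clique \textit{dependent} if they have flips which are not adjacent. By Example \ref{Four}, $v$ lies in a $d$-clique with four pairwise dependent vertices. We check that no boundary line $\ell$ does.

A $d$-clique containing $\ell$ consists of the twists of some $\Pi(\mu,\ell)$. Two of its regions can be dependent only if their curves bound a common pair of pants. So at most three of its regions are pairwise dependent. The flips of $\ell$ correspond to the other walls of the pants region $U\supset\ell$. A flip of a curve which does not bound the image of $U$ leaves $U$ unchanged, so it is adjacent to all the flips of $\ell$. That pair of pants has $\infty$ as one hole, so $\ell$ is dependent on at most two vertices.
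\end{proof}

\begin{proposition}\label{Automorphism}
Every automorphism $\Phi$ of $I(G)$ agrees with an element of $\widehat G_n$ on all boundary lines and on all twists adjacent to boundary lines.
\end{proposition}
\begin{proof}
By Korkmaz's theorem \cite{Kor}, the automorphism group of $\mathcal C$ is $\Mod^\pm(S_{0,n+1})$. So the map from the link of a boundary line $\ell$ to the link of $\Phi(\ell)$ is given by a mapping class $g_\ell$. If $\ell$ and $\ell'$ lie in the same region over $\gamma$, then $g_\ell\gamma=g_{\ell'}\gamma$.

Choose disjoint geodesic arcs $\alpha_1,\dots,\alpha_n$, in cyclic order, from $\infty$ to the cone points. Each lifts to segments which join two boundary lines through a preimage of a cone point. These segments cut $\widetilde O$ into polygons, which $\Delta$ permutes simply transitively. Let $\mathcal G$ be the graph whose vertices are the boundary lines and whose edges are these segments, labelled by $1,\dots,n$. Let $\beta_i$ be the curve surrounding $\alpha_i\cup\infty$, and let $H_i$ be the half twist about $\beta_i$.

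\textbf{Step 1. The class $g_\ell$ does not depend on $\ell$.}
Let $\ell$ and $\ell'$ be joined by an edge with label $i$. They lie in the same region over every curve disjoint from $\alpha_i$. So $g_\ell^{-1}g_{\ell'}$ fixes $\beta_i$ and all curves on its large side. That side is a sphere with $n\geq5$ holes, whose extended mapping class group acts faithfully on curves. Hence $g_{\ell'}=g_\ell H_i^k$ for some $k$, and reversing the edge changes the sign of $k$.

Going counterclockwise around a polygon gives $H_1^{k_1}\cdots H_n^{k_n}=1$. The half twist $H_i$ exchanges $\infty$ with the $i$-th cone point, so all $k_i$ are even. The element $x_i=H_i^2$ pushes $\infty$ around that cone point. By the Birman exact sequence, the $x_i$ generate the fundamental group of a sphere with $n$ punctures. The one defining relation says that their product, in one of the two cyclic orders, is trivial.

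Abelianizing, we see that all $k_i$ are equal to one number $2j$. In this free group, $x_1^j\cdots x_n^j=1$ holds only for $j=0$ and $j=e$, where $e\in\{1,-1\}$ depends only on the orientation. Two polygons with a common edge traverse it in opposite directions, so they have opposite values of $j$. Hence $j=0$ for every polygon. As $\mathcal G$ is connected, all $g_\ell$ are equal to one class $g$.

\textbf{Step 2. The class $g$ fixes $\infty$.}
Take $\ell,\ell'$ and $i$ as in Step 1. The distinct lines $\Phi(\ell)$ and $\Phi(\ell')$ lie in the same region over every curve disjoint from $g\beta_i$. By the observation at the start of this section, $\infty$ is not on the large side of $g\beta_i$. This holds for every $i$, so $g$ fixes $\infty$.

Thus $g$ lifts to $\widehat G_n$, and after composing with the inverse of a lift we may assume that $g=1$. Then $\Phi$ sends the region over $\gamma$ containing $\ell$ to the region over $\gamma$ containing $\Phi(\ell)$.

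\textbf{Step 3. The map $\Phi$ preserves the labelled graph $\mathcal G$.}
Choose a degenerate curve $\gamma$ whose arc meets $\alpha_i$ only at the $i$-th cone point. Consider a region $U$ over $\beta_i$ which contains a boundary line. The boundary lines in $U$ and the edges with label $i$ form a tree. Each edge of this tree crosses exactly one wall over $\gamma$, and distinct edges cross distinct walls.

Hence two boundary lines are joined by an edge with label $i$ exactly when they lie in the same region over $\beta_i$ and in adjacent regions over $\gamma$. Both $\Phi$ and its inverse preserve this condition.

\textbf{Step 4. Conclusion.}
An embedded cycle in $\mathcal G$ encloses some number $k\geq1$ of polygons and has length $k(n-2)+2$. So the cycles of length $n$ are exactly the polygons, and $\Phi$ permutes them. The polygons, with their labelled adjacencies, form the Cayley tree of $\Delta$. Therefore $\Phi$ acts on them as an element of $\Delta$.

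Composing with the inverse of this element, we may assume that $\Phi$ fixes every polygon. It then fixes every boundary line, which is the common vertex of two labelled sides of a polygon. Since $g=1$, it also fixes every region containing a boundary line.
\end{proof}

\section{Applications to Artin Groups}\label{Applications}

\subsection{Rigidity}

Let $G=G(O)$ with $m\geq4$. Choose standard flats $\Pi_1=\Pi(\mu_1,\ell_1)$ and $\Pi_2=\Pi(\mu_2,\ell_2)$, where $\ell_1\neq\ell_2$ are boundary lines and $\mu_1,\mu_2$ have no common curve. These flats have no common twist, so their coarse intersection is bounded by Lemma \ref{Intersection}. Hence for every $R$ there is $R'$ such that
\begin{equation}\label{Point}
N_R(x\Pi_1)\cap N_R(x\Pi_2)\subset B(x,R')\qquad\text{for all }x\in G.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Rigid}(1)]
Regard $f$ as a quasi-isometry of $G=G(O_n)$. By Theorem \ref{Invariance} and Proposition \ref{Automorphism}, after composing $f$ with a left multiplication, we may assume that $\Phi$ fixes the boundary lines and the twists adjacent to them. Then $f(x\Pi_i)\approx x\Pi_i$ for all $x\in G$ and $i=1,2$. So $f_*$ fixes the cycles $xz_{\Pi_i}$.

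By Lemma \ref{QICycles}, $f(x\Pi_i)\subset N_R(x\Pi_i)$, where $R$ depends only on $n,\lambda,\varepsilon$. Now \eqref{Point} gives $d(f(x),x)\leq R'$.

For uniqueness, suppose that left multiplication by $h\in\widehat G_n$ is at finite distance from the identity. Then $h$ fixes every twist ray. So it fixes the ends of every boundary line, and these are dense in $\partial\Delta$. Hence $h=1$.
\end{proof}

The following argument follows Mosher and Whyte's way of recognizing fibers \cite{Mos}.

\begin{lemma}\label{Descent}
Let $G=G(O)$ with $m\geq4$. A quasi-isometry $f$ of $\Z\times G$ sends each line $\Z\times\{x\}$ within uniformly bounded Hausdorff distance of another such line. Consequently it induces a quasi-isometry of $G$, whose constants depend only on those of $f$.
\end{lemma}
\begin{proof}
Every top-dimensional cycle in $\R\times\mathcal X$ is the product of $\R$ with a cycle of $G$, so its support is invariant under $\Z$. Let $f(0,x)=(t,x')$. By Lemma \ref{QICycles}, the line $\Z\times\{x'\}$ lies uniformly near $f(\Z\times x\Pi_i)$ for $i=1,2$. By \eqref{Point}, a quasi-inverse of $f$ sends this line uniformly near $\Z\times\{x\}$. A quasi-geodesic line in a neighborhood of a line is Hausdorff close to it, with uniform constants. The lemma follows.
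\end{proof}

\begin{proof}[Proof of Theorem \ref{Rigid}(2)]
By Lemma \ref{Model}, the given group $\Gamma$ has a proper cobounded quasi-action on $\Z\times G(O_n)$. By Lemma \ref{Descent}, this descends to a cobounded quasi-action on $G(O_n)$. Part (1) turns it into a homomorphism $\Gamma\to\widehat G_n$, and coboundedness shows that the image has finite index.

The kernel quasi-acts properly on the line $\Z\times\{1\}$. The elements of $\Gamma$ which keep the base point near this line have finitely many images in $\widehat G_n$, so they lie in finitely many cosets of the kernel. Hence the quasi-action of the kernel on the line is cobounded, and the kernel is two-ended.
\end{proof}

\subsection{Classification}

\begin{proposition}\label{DE}
For $n=6,7,8$, the groups $A(D_n)$ and $A(E_n)$ are not quasi-isometric.
\end{proposition}
\begin{proof}
Suppose that they are, and put $A=A(E_n)$. By Theorem \ref{Rigid}, there is a homomorphism $\psi:A\to\Mod^\pm(S_{0,n+1})$ whose image has finite index and fixes $\infty$. Let $\overline\psi:A\to\mathfrak S_n$ be the induced action on the other punctures. We first show that $\overline\psi$ has cyclic image.

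The diagram $E_n$ contains $A_{n-1}$, so $\overline\psi$ restricts to a homomorphism $\mathrm{Br}_n\to\mathfrak S_n$. By theorems of Artin and Lin \cite{Art}, \cite{Lin}, for $n\geq5$ such a homomorphism either has cyclic image or is the standard projection followed by an automorphism of $\mathfrak S_n$.

In the first case, the generators in $A_{n-1}$ have a common image. The remaining generator commutes with one of them and satisfies the braid relation with another, so it has the same image.

In the second case, all standard generators of $A$ map to involutions, since they are conjugate. So $\overline\psi$ factors through the Coxeter group of type $E_n$ and is onto. That Coxeter group has only one non-abelian composition factor, whose order is $25920$, $1451520$ or $174182400$, respectively. This exceeds $n!$, so $\mathfrak S_n$ is not a quotient. Thus the second case does not occur.

It follows that $\psi([A,A])$ lies in the pure group $Q_{n+1}$. The group $[A,A]$ is perfect \cite{MR}. On the other hand, $Q_{n+1}$ is an iterated extension of free groups, so it has no non-trivial perfect subgroup. Hence $\psi(A)$ is abelian, and it cannot have finite index.
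\end{proof}

\begin{proof}[Proof of Theorem \ref{Classification}]
The listed pairs are commensurable by Remark \ref{Known}(3). Conversely, let $A(X)$ and $A(X')$ be quasi-isometric. They have the same rank $n$, and we may assume that $n\geq3$.

Suppose first that $X'$ is $A_n$, $B_n$ or $D_4$. Then $A(X')$ is commensurable with $\Z\times G(O)$, where $G(O)$ is commensurable with one of the mapping class groups in Remark \ref{Known}(2). Argue as in the proof of Theorem \ref{Rigid}(2), using Lemma \ref{Descent} and the rigidity of that group. We obtain a homomorphism from $A(X)$ to the extended mapping class group, with two-ended kernel and finite index image.

The image has trivial center, so the center of $A(X)$ lies in the kernel and has finite index there. The pure Artin group of type $X$ is the product of its infinite cyclic center and a torsion-free group \cite{CuP}. This torsion-free factor therefore embeds in the extended mapping class group with finite index. So $A(X)$ and $A(X')$ are commensurable. By Remark \ref{Known}(3), $\{X,X'\}=\{A_n,B_n\}$.

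The only other pairs of equal rank are $(F_4,H_4)$, which is excluded, and $(D_n,E_n)$ for $n=6,7,8$, which are ruled out by Proposition \ref{DE}.
\end{proof}

\begin{thebibliography}{BKMM}
\bibitem[All]{All} D. Allcock, \textit{Braid pictures for Artin groups}, Trans. Amer. Math. Soc. 354 (2002).
\bibitem[Art]{Art} E. Artin, \textit{Braids and permutations}, Ann. of Math. 48 (1947).
\bibitem[BD]{BD} G. Bell and A. Dranishnikov, \textit{Asymptotic dimension}, Topology Appl. 155 (2008).
\bibitem[BE]{BE} R. Bieri and B. Eckmann, \textit{Groups with homological duality generalizing Poincar\'e duality}, Invent. Math. 20 (1973).
\bibitem[BHS]{BHS} J. Behrstock, M. Hagen and A. Sisto, \textit{Quasiflats in hierarchically hyperbolic spaces}, Duke Math. J. 170 (2021).
\bibitem[BKMM]{BKMM} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \textit{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).
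\bibitem[BKS]{BKS} M. Bestvina, B. Kleiner and M. Sageev, \textit{Quasiflats in CAT(0) 2-complexes}, Algebr. Geom. Topol. 16 (2016).
\bibitem[CrP]{CrP} J. Crisp and L. Paris, \textit{Artin groups of type $B$ and $D$}, Adv. Geom. 5 (2005).
\bibitem[CuP]{CuP} M. Cumplido and L. Paris, \textit{Commensurability in Artin groups of spherical type}, Rev. Mat. Iberoam. 38 (2022).
\bibitem[FLM]{FLM} B. Farb, A. Lubotzky and Y. Minsky, \textit{Rank-1 phenomena for mapping class groups}, Duke Math. J. 106 (2001).
\bibitem[FM]{FM} B. Farb and D. Margalit, \textit{A primer on mapping class groups}, Princeton University Press, 2012.
\bibitem[Ger]{Ger} S. Gersten, \textit{Quasi-isometry invariance of cohomological dimension}, C. R. Acad. Sci. Paris 316 (1993).
\bibitem[Ham]{Ham} U. Hamenst\"adt, \textit{Geometry of the mapping class groups III: quasi-isometric rigidity}, preprint, 2005.
\bibitem[Hua]{Hua} J. Huang, \textit{Top-dimensional quasiflats in CAT(0) cube complexes}, Geom. Topol. 21 (2017).
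\bibitem[KLS]{KLS} A. Kent, C. Leininger and S. Schleimer, \textit{Trees and mapping class groups}, J. Reine Angew. Math. 637 (2009).
\bibitem[Kor]{Kor} M. Korkmaz, \textit{Automorphisms of complexes of curves on punctured spheres and on punctured tori}, Topology Appl. 95 (1999).
\bibitem[KR]{KR} I. Kapovich and K. Rafi, \textit{On hyperbolicity of free splitting and free factor complexes}, Groups Geom. Dyn. 8 (2014).
\bibitem[Lin]{Lin} V. Lin, \textit{Braids and permutations}, preprint, 2004.
\bibitem[MH]{MH} C. Maclachlan and W. Harvey, \textit{On mapping-class groups and Teichm\"uller spaces}, Proc. London Math. Soc. 30 (1975).
\bibitem[Mos]{Mos} L. Mosher, \textit{Homology and dynamics in quasi-isometric rigidity of once-punctured mapping class groups}, in Geometric and cohomological methods in group theory, London Math. Soc. Lecture Note Ser. 358, 2009.
\bibitem[MR]{MR} J. Mulholland and D. Rolfsen, \textit{Local indicability and commutator subgroups of Artin groups}, preprint, 2006.
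\bibitem[Oh]{Oh} S. Oh, \textit{Quasi-isometry invariants of weakly special square complexes}, arXiv preprint, 2020.
\bibitem[Par]{Par} L. Paris, \textit{Artin groups of spherical type up to isomorphism}, J. Algebra 281 (2004).
\bibitem[Sor]{Sor} I. Soroko, \textit{Artin groups of types $F_4$ and $H_4$ are not commensurable with that of type $D_4$}, Topology Appl. 300 (2021).
\end{thebibliography}

\end{document}
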